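# Good $l$-filtrations beyond $GL_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parker proved that the induced modules of the quantum group $q$-$GL_3$ have good $l$-filtrations. We prove this for $q$-$GL_n$, for every $n$ and $l$, in characteristic $p>\binom{n-1}{2}$. We also prove it for $GL_4$ in every characteristic. For simple algebraic groups of any type we lower Andersen's bound $p\ge h(h-2)$ to $p>\frac12h(h-2)+3$. Finally, we show that Donkin's $p$-filtration conjecture, the expected general form of these results, is false for $SL_n$ whenever $n\ge4$ and $p\ge 11$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$. We consider two settings.

* **(Q)** $G$ is the Dipper–Donkin quantum group $q$-$GL_n(k)$, where $n\ge2$, $q$ is a primitive $l$th root of unity, $l\ge2$ and $p\ge0$. As in [Pa], we also allow $G=GL_n(k)$ with $l=p>0$. Put $\bar G=GL_n(k)$.
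* **(C)** $G=\bar G$ is a simple, simply connected algebraic group and $l=p>0$.

Let $F:G\to\bar G$ be the Frobenius morphism and $G_1$ its kernel. Bars indicate objects attached to $\bar G$. A *good $l$-filtration* of a $G$-module is a filtration with factors $L(\sigma)\otimes\bar\nabla(\nu)^F$, where $\sigma$ is $l$-restricted and $\nu$ is dominant. Jantzen [J1] asked, in the classical case, whether every induced module $\nabla(\lambda)$ has one.

Let $h$ be the Coxeter number. Write the highest coroot as $\alpha_0^\vee=\sum_{\alpha\in S}m_\alpha\alpha^\vee$, where $S$ is the set of simple roots. Put $m=\max m_\alpha$, so that $m\le 6$.

### Previous results

* Jantzen [J1] answered his question positively for $SL_3$, and for $\lambda$ far from the walls of the dominant chamber.
* Parker [Pa] did so for $q$-$GL_3$, for all $l$ and $p$, and described the filtrations explicitly.
* Parshall and Scott [PS] did so in setting (C) for $p\ge2h-2$, assuming Lusztig's character formula. That assumption can fail for primes larger than any fixed polynomial in $h$, by work of Williamson.
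* The best unconditional general bound is Andersen's $p\ge h(h-2)$, in setting (C); see [A2] and the survey in [B4, §2.3]. Andersen also treats type $B_2$ for all $p$.
* The answer can be negative for small $p$ outside type $A$, by Bendel, Nakano, Pillen and Sobaje [B2, B3].

### New results

**Theorem A.** *Every $\nabla(\lambda)$ has a good $l$-filtration in each of the following cases.*

1. *Setting (Q), with $n$ and $l$ arbitrary, and $p=0$ or $p>\binom{n-1}{2}$.*
2. *Setting (Q) with $n=4$, and either $p=3$ or $l=p=2$.*
3. *Setting (C) with $2p>h(h-2)+m$.*

*More precisely, every $G_1B$-composition series of $\hat Z(\lambda)=\operatorname{ind}_B^{G_1B}k_\lambda$ induces a good $l$-filtration of $\nabla(\lambda)$, once repeated terms are deleted.*

For $n=3$, case 1 puts no condition on $l$ or $p$, so it contains Parker's existence theorem. Cases 1 and 2 answer Jantzen's question for $GL_4$, hence for $SL_4$, in all characteristics. The table gives the least prime from which each result applies.

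| | $SL_4$ | $SL_5$ | $SL_6$ | $SL_7$ | $SL_8$ | $D_4$ | $F_4$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|
| Andersen | 11 | 17 | 29 | 37 | 53 | 29 | 127 | 853 |
| Theorem A | 2 | 7 | 11 | 17 | 23 | 17 | 67 | 431 |

The main tool is a theorem about arbitrary $\bar B$-modules. For a nonzero finite-dimensional $\bar B$-module $N$, define its *width* by
$$\operatorname{wd}(N)=\max_\xi\langle\xi,\alpha_0^\vee\rangle+\sum_{\alpha\in S}m_\alpha\max_\xi\langle\xi,-\alpha^\vee\rangle ,$$
where $\xi$ runs over the weights of $N$. The width does not change if all weights are translated by the same amount.

**Theorem B.** *If $p>0$ and $\operatorname{wd}(N)<2p$, then $\operatorname{ind}_{\bar B}^{\bar G}N$ has a good filtration.*

The weights of $N$ need not be dominant or small. The constant is sharp: the simple modules $L(p)$ for $SL_2$ and $L(\alpha_0)$ for $SL_p$ have width $2p$ and no good filtration.

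Donkin conjectured in 1990 that, in setting (C), a module $M$ has a good $p$-filtration if and only if $\mathrm{St}\otimes M$ has a good filtration. This would give a good $p$-filtration of every $\nabla(\lambda)$. The "only if" part holds for $p\ge2h-4$ [B1]. The conjecture has been verified only for $SL_2$ ([A1]; see [B5, §1.2]), and the counterexamples in [B2, B3] have $p\le3$. We show that no lower bound on $p$ repairs it.

**Theorem C.** *In setting (C), suppose that $p\ge11$ and that the Dynkin diagram has a subdiagram of type $A_3$. Then there is a finite-dimensional $G$-module $M$ such that $\mathrm{St}\otimes M$ has a good filtration but $M$ has no good $p$-filtration.*

The bounds in Theorem A are still quadratic in $h$. We do not settle $q$-$GL_4$ when $p=2$ and $q\ne1$, and we do not extend Parker's diagrams of extensions between the factors.

Inducing a composition series of $\hat Z(\lambda)$ is Jantzen's idea. Andersen [A2] passes through a Levi subgroup depending on $\lambda$ and needs the relevant induced modules of that subgroup to be simple. We instead use a separate Levi subgroup for each $\operatorname{Ext}^1$-group that could obstruct a good filtration.

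## 2. Notation and standard facts

All modules are finite-dimensional. We follow [J2]. Thus $B$ is the negative Borel subgroup, $X\supset X^+\supset X_1$ are the weights, the dominant weights and the $l$-restricted weights, and $W$ is the Weyl group. For $GL_n$ we take $\rho=(n-1,\dots,1,0)$. Put $\mathrm{St}=L((l-1)\rho)$, and $\bar\nabla(\nu)=0$ for $\nu\notin X^+$.

We use the following facts. See [J2, II.3, II.9, II.10] for algebraic groups, and [D1], [D2, Ch. 3], [Pa, §1] for the quantum case.

* **(F1)** The $G_1$-fixed points of a $G$-module (resp. $G_1B$-module) form a submodule $Y^F$, where $Y$ is a $\bar G$-module (resp. $\bar B$-module).
* **(F2)** For $\sigma\in X_1$, the module $L(\sigma)$ is simple over $G_1$. Hence each submodule of $L(\sigma)\otimes Y^F$ is $L(\sigma)\otimes Y_1^F$ for a submodule $Y_1\subseteq Y$. The simple $G_1B$-modules are $\hat L(\sigma+l\nu)=L(\sigma)\otimes k_{l\nu}$, and $\operatorname{ind}_{G_1B}^G\hat L(\sigma+l\nu)=L(\sigma)\otimes\bar\nabla(\nu)^F$.
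* **(F3)** $\mathrm{St}$ is projective over $G_1$, and $\operatorname{ch}\hat Z(\lambda)=e^{\lambda-(l-1)\rho}\operatorname{ch}\mathrm{St}$.
* **(F4)** (Linkage.) If $\hat L(\mu)$ is a composition factor of $\hat Z(\lambda)$, then $\lambda+\rho\in W(\mu+\rho)+lX$.

A module $Y$ for a reductive group has a good filtration if and only if $\operatorname{Ext}^1(\Delta(\nu),Y)=0$ for all dominant $\nu$ [J2, II.4.16]. The class of such modules is closed under direct summands, cokernels of injective maps, and tensor products [J2, II.4.16, II.4.17, II.4.21].

## 3. Proof of Theorem B

In this section $p>0$. We write $H=\bar G$ and drop all other bars. Let $f_\alpha^{(r)}$ be the divided powers of the root vector of weight $-\alpha$. For $I\subseteq S$, let $P_I\supseteq B$ be the parabolic subgroup and $H_I$ its Levi factor, with modules $\Delta_I(\nu)$, $\nabla_I(\nu)$ and $L_I(\nu)$.

The first lemma is the known presentation of a Weyl module over $B$ (cf. [APW, 1.20]). We include a proof, modelled on [J2, II.2.6].

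**Lemma 3.1.** *Let $\nu\in X^+$, let $Y$ be a $B$-module, and let $v\in Y_\nu$ satisfy $f_\alpha^{(r)}v=0$ for all $\alpha\in S$ and $r>\langle\nu,\alpha^\vee\rangle$. Then some $B$-homomorphism $\Delta(\nu)\to Y$ sends the highest weight vector to $v$.*

*Proof.* Define $\phi:U^+B\to Y$ by $\phi(ub)=b^{-1}v$. For $\alpha\in S$ we have $\dot s_\alpha U^+B=U'\dot s_\alpha U_\alpha B$, where $U'$ is the product of the other positive root subgroups. For $t\neq0$,
$$\dot s_\alpha x_\alpha(t)=x_\alpha(-t^{-1})\,\alpha^\vee(-t^{-1})\,x_{-\alpha}(t^{-1}).$$
Therefore
$$\phi(u'\dot s_\alpha x_\alpha(t)b)=b^{-1}\sum_{r\ge0}(-t)^{\langle\nu,\alpha^\vee\rangle-r}f_\alpha^{(r)}v .$$
By hypothesis this is polynomial in $t$. So $\phi$ is regular outside a set of codimension at least two, and hence on $H$. It is a $U^+$-fixed vector of weight $\nu$ in $\operatorname{ind}_B^HY$, and so gives a map $\Delta(\nu)\to\operatorname{ind}_B^HY$. Compose this map with evaluation at $1$. ∎

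For a $B$-module $N$ and $\nu\in X^+$, put
$$I(\nu,N)=\{\alpha\in S:\ N_{\nu-r\alpha}\ne0\text{ for some }r>\langle\nu,\alpha^\vee\rangle\}.$$

**Lemma 3.2.** *Let $I=I(\nu,N)$. If $\operatorname{Ext}^1_{H_I}(\Delta_I(\nu),\operatorname{ind}_B^{P_I}N)=0$, then $\operatorname{Ext}^1_H(\Delta(\nu),\operatorname{ind}_B^HN)=0$.*

*Proof.* Take an extension of $H$-modules
$$0\to\operatorname{ind}_B^HN\to V\to\Delta(\nu)\to0.$$
Push it out along the restriction map $\operatorname{ind}_B^HN\to\operatorname{ind}_B^{P_I}N$ to get a $P_I$-module $V'$. Push out again along evaluation to get an extension of $B$-modules
$$0\to N\to V''\to\Delta(\nu)\to0 .$$

By hypothesis, the natural $H_I$-map $\Delta_I(\nu)\to\Delta(\nu)$ lifts to $V'$. Let $v\in V''_\nu$ be the image of the highest weight vector under $\Delta_I(\nu)\to V'\to V''$.

Let $\alpha\in S$ and $r>\langle\nu,\alpha^\vee\rangle$. If $\alpha\in I$, then $f_\alpha^{(r)}v=0$ because this relation holds in $\Delta_I(\nu)$. If $\alpha\notin I$, then $f_\alpha^{(r)}v$ maps to zero in $\Delta(\nu)$, so it lies in $N_{\nu-r\alpha}=0$.

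The highest weight vector generates $\Delta(\nu)$ over $B$. So Lemma 3.1 splits $V''\to\Delta(\nu)$. Hence the evaluation map $\operatorname{ind}_B^HN\to N$ extends to a $B$-map $V\to N$. By Frobenius reciprocity, the identity of $\operatorname{ind}_B^HN$ extends to an $H$-map $V\to\operatorname{ind}_B^HN$. Thus the original extension splits. ∎

For a connected subset $J\subseteq S$, let $\alpha_J^\vee$ be the highest coroot of the root system $R_J$ spanned by $J$.

**Proposition 3.3.** *Suppose that $\operatorname{ind}_B^HN$ has no good filtration. Let $\Lambda=\{\xi+\rho:N_\xi\ne0\}$. Then there are $x\in\rho+X^+$, $x'\in\Lambda$ and a nonempty connected $J\subseteq S$ with the following properties.*

1. *For each $\alpha\in J$ there is $r\ge\langle x,\alpha^\vee\rangle$ with $x-r\alpha\in\Lambda$.*
2. *$\langle x',\alpha^\vee\rangle>0$ for all $\alpha\in J$. Moreover $x'-x=\delta+\delta'$, where $0\ne\delta\in\mathbb ZJ$ and $\delta'$ is an integral combination of simple roots orthogonal to $J$.*
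3. *$\langle x+x',\alpha_J^\vee\rangle\ge2p$.*

*Proof.* Choose $\nu\in X^+$ with $\operatorname{Ext}^1_H(\Delta(\nu),\operatorname{ind}_B^HN)\ne0$, and put $I=I(\nu,N)$.

Induction is left exact. So the $H_I$-module $\operatorname{ind}_B^{P_I}N$ has a filtration whose factors are submodules of modules $\nabla_I(\xi)$, with $\xi$ an $I$-dominant weight of $N$. By Lemma 3.2, one such $\nabla_I(\xi)$ has a composition factor $L_I(\xi')$ with $\operatorname{Ext}^1_{H_I}(\Delta_I(\nu),L_I(\xi'))\ne0$. Then $\nu<\xi'\le\xi$, and these three weights are linked for $H_I$ [J2, II.6.13, II.6.20].

Put $x=\nu+\rho$ and $x'=\xi+\rho$. Then $x'\neq x$, and $x'=wx+p\beta$ for some $w\in W_I$ and $\beta\in\mathbb ZI$. Choose a connected component $J$ of $I$ on which $x'-x\in\mathbb ZI$ has nonzero component. Properties 1 and 2 hold.

Use a subscript $J$ for projection to the weight lattice of $R_J$. Then $x'_J=w_Jx_J+p\beta_J$ with $w_J\in W_J$. Since $x_J$ and $x'_J$ are distinct dominant weights, $\beta_J\ne0$. A nonzero element of the root lattice is not conjugate to a minuscule weight. So $\langle\beta_J,\gamma^\vee\rangle\ge2$ for some $\gamma\in R_J$, and
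$$2p\le\langle x'_J,\gamma^\vee\rangle+\langle x_J,-w_J^{-1}\gamma^\vee\rangle\le\langle x'+x,\alpha_J^\vee\rangle .$$
This is property 3. ∎

*Proof of Theorem B.* Suppose that $\operatorname{ind}_B^HN$ has no good filtration, and take $x,x',J$ as in Proposition 3.3. Put $c_\alpha=\min_{y\in\Lambda}\langle y,\alpha^\vee\rangle$. Property 1 gives $\langle x,\alpha^\vee\rangle\le-c_\alpha$ for $\alpha\in J$.

Write $\alpha_J^\vee=\sum_{\alpha\in J}m'_\alpha\alpha^\vee$, so that $m'_\alpha\le m_\alpha$. Since $x'\in\Lambda$, each number $\langle x',\alpha^\vee\rangle-c_\alpha$ is nonnegative. Property 3 now gives
$$2p\le\sum_{\alpha\in J}m'_\alpha\big(\langle x',\alpha^\vee\rangle-c_\alpha\big)\le\sum_{\alpha\in S}m_\alpha\big(\langle x',\alpha^\vee\rangle-c_\alpha\big)\le\operatorname{wd}(N).$$
This contradicts the hypothesis. ∎

## 4. Proof of Theorem A

Let $0=N_0\subset\dots\subset N_r=\hat Z(\lambda)$ be a $G_1B$-composition series. The modules $M_j=\operatorname{ind}_{G_1B}^GN_j$ filter $\nabla(\lambda)$.

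Fix $j$, and write $N_j/N_{j-1}=\hat L(\sigma+l\nu)$ with $\sigma\in X_1$. By left exactness and (F2),
$$M_j/M_{j-1}\cong L(\sigma)\otimes Y_j^F\quad\text{for a submodule }Y_j\subseteq\bar\nabla(\nu).$$
We must show that $Y_j$ is $0$ or $\bar\nabla(\nu)$. This is clear if $p=0$, so assume $p>0$.

### 4.1. Passing to the classical group

Put $\tau=(l-1)\rho-\sigma\in X_1$ and $E=L(\tau)$. Using (F1), define a functor $\Phi$ by
$$\Phi(N)^F=\operatorname{Hom}_{G_1}(\mathrm{St},E\otimes N).$$
It takes $G_1B$-modules to $\bar B$-modules and $G$-modules to $\bar G$-modules. It is a variant of the generalized Frobenius contractions of [B1, §3]. By (F3) it is exact, and
$$\dim\Phi(N)_\xi=[E\otimes N:\mathrm{St}\otimes k_{l\xi}]_{G_1B}. \tag{1}$$

**Lemma 4.1.**

* *(a) $\Phi(\operatorname{ind}_{G_1B}^GN)\cong\operatorname{ind}_{\bar B}^{\bar G}\Phi(N)$ for every $G_1B$-module $N$.*
* *(b) $\Phi(L(\sigma)\otimes Y^F)\cong Y$ for every $\bar G$-module $Y$.*
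* *(c) There are $w\in W$ and $\kappa\in X$ such that every weight of $\Phi(\hat Z(\lambda))$ has the form $\kappa+wy$, where $y\in X$ and $\tau+ly$ is a weight of $E$.*

*Proof.* (a) Let $Y$ be a $\bar G$-module. The tensor identity and Frobenius reciprocity give natural isomorphisms
$$\operatorname{Hom}_{\bar G}(Y,\Phi(\operatorname{ind}N))\cong\operatorname{Hom}_G(\mathrm{St}\otimes Y^F,E\otimes\operatorname{ind}N)\cong\operatorname{Hom}_{G_1B}(\mathrm{St}\otimes Y^F,E\otimes N).$$
The last space is $\operatorname{Hom}_{\bar B}(Y,\Phi(N))$, which proves (a).

(b) The highest weight of $E\otimes L(\sigma)$ is $(l-1)\rho$, with multiplicity one. By (1), the weight $0$ occurs once in $\Phi(L(\sigma))$, and every weight $\xi$ satisfies $l\xi\le0$. The set of weights is $W$-stable, so $\Phi(L(\sigma))=k$. Now use $\Phi(L(\sigma)\otimes Y^F)\cong\Phi(L(\sigma))\otimes Y$.

(c) By (F3),
$$\operatorname{ch}(E\otimes\hat Z(\lambda))=\sum_\gamma\dim E_\gamma\operatorname{ch}\hat Z(\lambda+\gamma).$$
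The module $\hat Z(\lambda+\gamma)$ has the same dimension as $\mathrm{St}$. So it has $\mathrm{St}\otimes k_{l\xi}$ as a composition factor only if $\lambda+\gamma=(l-1)\rho+l\xi$. By (1), each weight $\xi$ of $\Phi(\hat Z(\lambda))$ therefore satisfies
$$l(\xi+\rho)=\lambda+\rho+\gamma$$
for some weight $\gamma$ of $E$.

Since $\sigma+\rho=l\rho-\tau$, fact (F4) gives $w\in W$ and $\kappa\in X$ with $\lambda+\rho=l(\kappa+\rho)-w\tau$. Put $y=w^{-1}(\xi-\kappa)$. Then $\tau+ly=w^{-1}\gamma$, which is a weight of $E$. ∎

It now suffices to prove the following.

**Claim.** *In each case of Theorem A, $\operatorname{ind}_{\bar B}^{\bar G}N$ has a good filtration for every nonzero $\bar B$-submodule $N$ of $\Phi(\hat Z(\lambda))$.*

Indeed, the Claim and (a) show that $\Phi(M_{j-1})$ and $\Phi(M_j)$ have good filtrations. By (b) and exactness their quotient is $Y_j$, which therefore has one too. If $Y_j\ne0$, it contains some $\bar\nabla(\nu')$. Comparing socles gives $\nu'=\nu$, so $Y_j=\bar\nabla(\nu)$.

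### 4.2. The Claim in case 3

Let $\kappa+wy$ be a weight of $N$ as in (c), and let $\beta$ be any root. Since $\tau+ly$ is a weight of $L(\tau)$ and $\tau\in X_1$,
$$l\langle y,\beta^\vee\rangle\le\langle\tau,\alpha_0^\vee-\beta^\vee\rangle\le(l-1)\langle\rho,\alpha_0^\vee-\beta^\vee\rangle .$$
The integer $\langle\rho,\alpha_0^\vee-\beta^\vee\rangle$ is positive unless $\beta=\alpha_0$. Hence
$$\langle y+\rho,\beta^\vee\rangle\le h-2\quad(\beta\ne\alpha_0),\qquad\langle y+\rho,\alpha_0^\vee\rangle\le h-1.$$

By translation invariance, we may compute $\operatorname{wd}(N)$ from the weights $w(y+\rho)$. The coefficients in the definition of width sum to $1+\sum m_\alpha=h$. At most one of the roots $\alpha_0$ and $-\alpha$ $(\alpha\in S)$ equals $w\alpha_0$. Thus
$$\operatorname{wd}(N)\le h(h-2)+m<2p,$$
and Theorem B applies.

### 4.3. The Claim in case 1

Let $d_i$ be the difference between the largest and smallest $i$th coordinates of weights of $N$. Then
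$$\operatorname{wd}(N)=\max(\xi_1-\xi_n)+\sum_{i<n}\max(\xi_{i+1}-\xi_i)\le d_1+\dots+d_n .$$

For $y$ as in (c) we have
$$\tau_n\le\tau_i+ly_i\le\tau_1. \tag{2}$$
Since $\tau_1-\tau_i\le(l-1)(i-1)$, this gives $y_1\le0$, and $y_i\le i-2$ for $i>1$. Similarly $y_n\ge0$, and $y_i\ge-(n-i-1)$ for $i<n$.

So two of the $d_i$ are at most $n-2$, and the others are at most $n-3$. Therefore
$$\operatorname{wd}(N)\le2(n-2)+(n-2)(n-3)=(n-1)(n-2)<2p,$$
and Theorem B applies.

### 4.4. The Claim in case 2

Here $n=4$. By the estimates of §4.3, all $d_i\le2$, and at most two of them equal $2$.

Suppose the Claim fails. Take $x,x'$ and $J=\{\alpha_s,\dots,\alpha_{t-1}\}$ from Proposition 3.3. By property 1, for each $s\le i<t$ some element of $\Lambda$ has $i$th coordinate at most $x_{i+1}$ and $(i+1)$st coordinate at least $x_i$. Since also $x'\in\Lambda$, we get
$$d_s\ge x'_s-x_{s+1},\qquad d_i\ge x_{i-1}-x_{i+1}\ \ (s<i<t),\qquad d_t\ge x_{t-1}-x'_t. \tag{3}$$
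By property 2, $(x_s,\dots,x_t)$ and $(x'_s,\dots,x'_t)$ are distinct, strictly decreasing sequences of integers with the same sum.

Suppose $t-s\ge2$. The middle inequalities in (3) force $x_s,\dots,x_t$ to be consecutive integers, and $d_{s+1}=2$. If $x'_s\le x_s$, then $x'_i\le x_i$ for all $s\le i\le t$, which is impossible. So $x'_s>x_s$, and likewise $x'_t<x_t$. Now (3) gives $d_s=d_t=2$. Thus three of the $d_i$ equal $2$, a contradiction.

Hence $t=s+1$. Property 3 and (3) give
$$2p\le(x'_s-x_t)+(x_s-x'_t)\le d_s+d_t\le4 .$$
This excludes $p=3$. If $l=p=2$, then $\tau_1-\tau_4\le3$, so (2) gives $d_i\le1$ for all $i$. This is again a contradiction. Theorem A is proved. ∎

## 5. Proof of Theorem C

First let $G=SL_4$ and $p\ge11$. We write weights as elements of $\mathbb Z^4$ modulo $(1,1,1,1)$. We use three published results.

* **(T1)** For $\sigma\in X_1$, the tilting module $Q(\sigma)=T(2(p-1)\rho+w_0\sigma)$ restricts to the projective cover of $L(\sigma)$ over $G_1T$ and over $G_1$. This holds for $p\ge2h-2$ [J2, II.11.11, II.E.9].
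* **(T2)** Define $\Psi_\sigma(M)^F=\operatorname{Hom}_{G_1}(Q(\sigma),M)$. Then $\mathrm{St}\otimes M$ has a good filtration if and only if $\Psi_\sigma(M)$ has one for every $\sigma\in X_1$ ([KN, Theorem 9.2.3]; see also [B1, Theorem 2.4.1]).
* **(T3)** Let $\mu\in X$ have dominant $W$-conjugate $\mu^+$. If $\mu^+-\rho\uparrow(p-2)\rho$, then $\hat Z((p-1)\rho+\mu)$ occurs in a $\hat Z$-filtration of the $G_1T$-module $Q(0)$ ([So, Theorem 1.1]; see also [B4, §3.4]).

By (T1), each $\Psi_\sigma$ is exact. For $\sigma'\in X_1$, the module $\Psi_\sigma(L(\sigma')\otimes Y^F)$ is $Y$ if $\sigma'=\sigma$, and $0$ otherwise. In particular, $\Psi_\sigma$ takes modules with a good $p$-filtration to modules with a good filtration.

Put
$$\gamma=(2,0,-1,-1),\qquad\eta=(p-4,0,0,0),\qquad\zeta=(p-3,0,0,-1).$$
The weights $\gamma$ and $\eta$ lie in the lowest alcove. We have $\zeta+\rho=(p,2,1,-1)$, and $\alpha_0^\vee$ is the only positive coroot whose value on it exceeds $p$. So the sum formula [J2, II.8.19] gives an exact sequence
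$$0\to L(\zeta)\to\nabla(\zeta)\xrightarrow{\ \psi\ }L(\eta)\to0. \tag{4}$$

**Lemma 5.1.** *There is a surjective homomorphism $\phi:L(\gamma)\otimes L(\eta)\to L(\zeta)$.*

*Proof.* The source is $\Delta(\gamma)\otimes\Delta(\eta)$, which has a Weyl filtration. By Pieri's rule its factors are the $\Delta(\xi)$ with $\sum\xi_i=p-4$ and
$$\xi_1\ge2\ge\xi_2\ge0\ge\xi_3\ge-1=\xi_4 .$$
Thus $\zeta$ occurs and $\eta$ does not. So the source has a nonzero map to $\nabla(\zeta)$ and none to $\nabla(\eta)=L(\eta)$. By (4), the image of that nonzero map is $L(\zeta)$. ∎

**Lemma 5.2.** *$L(\gamma)^F$ is a composition factor of $Q(0)$.*

*Proof.* Put $\lambda=2(p-1)\rho$, so that $\nabla(\lambda)$ is a quotient of $Q(0)$. Let $\chi$ denote the Weyl character. Taking Euler characteristics of induction gives
$$\operatorname{ch}\nabla(\lambda)=\sum_{\sigma\in X_1,\ \nu\in X}[\hat Z(\lambda):\hat L(\sigma+p\nu)]\operatorname{ch}L(\sigma)\,\chi(\nu)^F .$$
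Only terms with $\sigma=0$ contribute to the multiplicity of $L(\gamma)^F$. In such a term $p\nu-(p-1)\rho$ is a weight of $\mathrm{St}$. Hence $p\langle\nu,\alpha^\vee\rangle\ge-2(p-1)$, and so $\langle\nu,\alpha^\vee\rangle\ge-1$, for all $\alpha\in S$. Thus $\chi(\nu)$ is zero or the character of a module. It follows that
$$[\nabla(\lambda):L(\gamma)^F]\ge[\hat Z(\lambda):\hat L(p\gamma)]=[\hat Z((p-1)\rho+\mu):\hat L(0)],$$
where
$$\mu=(p-1)\rho-p\gamma=(p-3,\,2p-2,\,2p-1,\,p).$$

By reciprocity [J2, II.11.4], the last multiplicity is that of $\hat Z((p-1)\rho+\mu)$ in $Q(0)$. Reflect $(p-1)\rho$ first in the hyperplane $x_1-x_4=2p$ and then in $x_1-x_3=p$. This gives the descending chain
$$(3p-3,2p-2,p-1,0)>(2p,2p-2,p-1,p-3)>(2p-1,2p-2,p,p-3)=\mu^+ .$$
So $\mu^+-\rho\uparrow(p-2)\rho$, and (T3) applies. ∎

### 5.1. The module

By Lemma 5.2, some quotient $D$ of $Q(0)$ contains $L(\gamma)^F$ as a submodule. The $G_1$-head of $D$ is $k$. The projection $\pi:D\to k$ is a $G$-map, so it kills $L(\gamma)^F$. Define
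$$\tilde M=\{(u,y)\in(D\otimes L(\eta)^F)\oplus\nabla(\zeta)^F:\ (\pi\otimes1)(u)=\psi(y)\},$$
$$M=\tilde M\big/\{(v,\phi(v)):\ v\in L(\gamma)^F\otimes L(\eta)^F\}.$$
The map $(u,y)\mapsto\psi(y)$ induces a surjection $\varepsilon:M\to L(\eta)^F$.

**The module $\mathrm{St}\otimes M$ has a good filtration.** If $L(\sigma+p\nu)$ is a composition factor of $D$, then $p\langle\nu,\alpha_0^\vee\rangle\le6(p-1)$. So $\langle\nu+\rho,\alpha_0^\vee\rangle\le8<p$. Hence each $\Psi_\sigma(D)$ is a direct sum of modules $L(\nu)=\nabla(\nu)$ from the lowest alcove.

For $\sigma\ne0$ we have $\Psi_\sigma(M)\cong\Psi_\sigma(D)\otimes L(\eta)$, which has a good filtration.

For $\sigma=0$, write $\Psi_0(D)=k\oplus L(\gamma)\oplus C$, where $L(\gamma)\oplus C=\ker\Psi_0(\pi)$ and $L(\gamma)$ comes from the chosen submodule of $D$. Then
$$\Psi_0(\tilde M)\cong(L(\gamma)\otimes L(\eta))\oplus(C\otimes L(\eta))\oplus\nabla(\zeta).$$
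The map $(v,c,y)\mapsto(c,y-\phi(v))$ induces an isomorphism
$$\Psi_0(M)\cong(C\otimes L(\eta))\oplus\nabla(\zeta), \tag{5}$$
under which $\Psi_0(\varepsilon)=(0,\psi)$. This module also has a good filtration. Now apply (T2).

**The module $M$ has no good $p$-filtration.** Choose a linear section $s$ of $\psi$. The formula $u\mapsto(u,s(\pi\otimes1)u)$ defines a $G_1$-map $D\otimes L(\eta)^F\to M$. This map is surjective, because $\phi$ is surjective and $(0,\phi(v))=(-v,0)$ in $M$. The $G_1$-head of its source has dimension $\dim L(\eta)$. So $\varepsilon$ is the projection of $M$ onto its $G_1$-head.

Suppose that $M$ has a good $p$-filtration. Its top factor is semisimple over $G_1$, and so is a nonzero quotient of the simple $G$-module $L(\eta)^F$. The penultimate term of the filtration is therefore $\ker\varepsilon$. Hence $\Psi_0(\ker\varepsilon)$ has a good filtration.

By (5), however, $\Psi_0(\ker\varepsilon)$ has $L(\zeta)$ as a direct summand. By (4), $L(\zeta)$ has no good filtration. This contradiction proves Theorem C for $SL_4$.

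### 5.2. Other groups

We pass from a Levi subgroup to $G$, in the spirit of [B3]. Let $I\subseteq S$ have type $A_3$. Let $P\supseteq B$ be the parabolic subgroup, with Levi factor $H_I$ and derived group $H_I'=SL_4$.

The weights of the module $M$ above lie in a single coset of the root lattice. So $M$ extends to an $H_I$-module with weights in one coset $\Omega$ of $\mathbb ZI$. Inflate it to $P$ and twist by a large multiple of $\sum_{\alpha\notin I}\omega_\alpha$, which defines an ample line bundle on $G/P$. We may then assume two things:

* all $I$-dominant weights of $\mathrm{St}\otimes M$ are dominant;
* evaluation from $M'=\operatorname{ind}_P^GM$ to $M$ is surjective.

The restriction of $\mathrm{St}$ to $SL_4$ is tilting, and is projective over the Frobenius kernel. By [J2, II.E.8], its indecomposable summands have highest weights in $(p-1)\rho+X^+$, taken for $SL_4$. Each is therefore a summand of the Steinberg module of $SL_4$ tensored with a tilting module. Hence $\mathrm{St}\otimes M$ has a good filtration over $H_I$.

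As a $P$-module, $\mathrm{St}\otimes M$ is filtered by the $H_I$-summands belonging to the cosets of $\mathbb ZI$, with the unipotent radical acting trivially on each factor. So it has a $P$-filtration by modules $\nabla_I(\xi)$ with $\xi$ dominant. By Kempf's vanishing theorem, $\mathrm{St}\otimes M'=\operatorname{ind}_P^G(\mathrm{St}\otimes M)$ has a good filtration.

Now consider the exact functor $Y\mapsto Y_\Omega=\bigoplus_{\xi\in\Omega}Y_\xi$ from $G$-modules to $H_I$-modules. Restriction to the big cell embeds $M'$ in $k[U_I^+]\otimes M$, where $U_I^+$ is the opposite unipotent radical. So all weights of $M'$ lie in $\Omega-\mathbb NS$. As evaluation is surjective, it also follows that $M'_\Omega\cong M$.

On a subquotient $L(\sigma)\otimes\nabla(\nu)^F$ of $M'$, the functor gives $L_I(\sigma)\otimes\nabla_I(\nu)^F$ if $\sigma+p\nu\in\Omega$, and zero otherwise [J2, II.5.21]. A good $p$-filtration of $M'$ would thus give one of the $SL_4$-module $M$. So $M'$ has none. ∎
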